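# Ferromagnetic planar rotators are massless at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rotator model with potential $U$ places an angle $\theta_x$ at each vertex of a lattice, with weight $\exp(-\beta\sum U(\theta_x-\theta_y))$. In two dimensions its correlations are predicted to decay as a power at low temperature, whatever the precise form of $U$.

We prove a power-law lower bound for every potential that is nondecreasing in the angle between the spins and is $C^1$, with nonzero slope on either side, near its minimum. The earlier proofs known to us need either positive Fourier weights or a constraint forbidding vortices. We also show that large boxes are crossed, with uniformly positive probability, by paths along which the spin is almost constant. The method applies to all planar lattices with bounded degrees and faces, and allows additional finite-range interactions.

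## 1. Introduction

Berezinskii [5] and Kosterlitz and Thouless [17] predicted in the early 1970s that two-dimensional spin systems with $O(2)$ symmetry have a low-temperature phase with power-law correlations. Such a system can be placed on any planar lattice. We begin with the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2$.

A *potential* is a function $U:\mathbb R/2\pi\mathbb Z\to[0,\infty]$ with $U(0)=0$. The rotator model at inverse temperature $\beta$ is the law of angles $(\theta_x)$ with density proportional to $\exp(-\beta\sum_{x\sim y}U(\theta_x-\theta_y))$. Its two-point function is $G(x)=\mathbb E\cos(\theta_0-\theta_x)$. We call $U$ *admissible* if:

- **(U1)** $U$ is even and nondecreasing on $[0,\pi]$;
- **(U2)** $U$ is $C^1$ in a neighbourhood of $0$, and $U'(t)>0$ for all small $t>0$.

The XY model is the case $U=1-\cos$. For bounded $U$ and small $\beta$, correlations decay exponentially. For finite continuous $U$, infinite-volume correlations are bounded above by a negative power at every $\beta$ [12]. The difficulty in the prediction is therefore the lower bound at large $\beta$.

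Fröhlich and Spencer [11] obtained this bound for the XY and Villain models. Proofs based on the delocalisation theorem of Lammers [18] were later found by van Engelenburg and Lis [9] and by Aizenman, Harel, Peled and Shapiro [3]. Recent extensions include [7, 22], and the low-temperature scaling limit of the XY and Villain spin fields has been announced in [19].

These results concern special potentials. The Fourier coefficients of $e^{-\beta U}$ serve as the weights of a dual height function, and Ginibre's inequality [14] transfers the conclusion to some further models. Both tools require positivity in Fourier space. This already fails for $U(t)=t^2$ on $[-\pi,\pi]$: for every $\beta>0$, two integrations by parts show that the coefficients of large even order are negative.

A different approach, proposed by Patrascioiu and Seiler [20] and carried out by Aizenman [1], uses percolation; see also [21]. It gives a lower bound of order $n^{-2}$ provided that $U=\infty$ beyond the angle $\pi/4$, which excludes vortices. To our knowledge, the lower bound for general ferromagnetic potentials with vortices has remained open. We prove it here.

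**Theorem 1.** *Let $U$ be admissible. There exists $\beta_0<\infty$ such that, for all $\beta\ge\beta_0$, $n\ge1$ and $L>2n$, the function $G$ is nonnegative and*
$$\sum_{j=-n}^{n}G(n,j)\ge\frac1{4(n+1)}.\tag{1}$$
*If moreover $n$ and $L$ are even, then $G(n,0)\ge 1/(16n^2)$.*

**Remark 2.** Theorem 1 is deduced from Corollary 5, which we prove for every planar graph with bounded degrees and faces. That corollary uses no lattice symmetry. It allows the potential to vary from edge to edge within a finite family, and it allows additional, nonplanar edges.

The bounds pass to any limit of the torus measures. For $\beta\ge\beta_0$, such a limit has infinite susceptibility and no exponential decay. The proof also shows that spins in an arbitrarily short arc form macroscopic paths at low temperature (Theorem 6). As far as we know, this is new even for the XY model.

We do not obtain the predicted exponent, which tends to $0$ as $\beta\to\infty$. Nor do we treat potentials that violate (U1).

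Our treatment of vortices resembles an argument that Kiss, Manolescu and Sidoravicius [16] introduced for self-destructive percolation. When defects have a fixed positive density, one selects a crossing that uses them as sparingly as possible. Minimality forces long connections around its *passage points*, and one sums over their possible positions. In [16] the forced event has six arms, and a count of merger trees shows that the sum converges. Here the forced event is pivotality, for which we have no summable bound. We control the sum by a comparison with an auxiliary noise, using a differential inequality in the manner of Aizenman and Grimmett [2].

The use of reflections goes back to Wolff [23] and to [1, 20]; see also [6]. Our bond variables are of Edwards–Sokal type [8].

### Organization of the paper

Section 2 sets up the general model. Section 3 states the central crossing estimate, Theorem 4, and derives the other results from it. Section 4 collects the facts about reflections that we need. Theorem 4 is proved in Section 5.

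## 2. Definitions and notation

### 2.1. The model

Fix an integer $\Delta\ge4$ and a finite family $\mathcal U$ of admissible potentials. Let $(V,E)$ be a finite simple graph with degrees at most $\Delta$, and let $U_e\in\mathcal U$ for each $e\in E$. Under $\mathbb P$, the angles $(\theta_x)_{x\in V}$ have density proportional to
$$\exp\Big(-\beta\sum_{uv\in E}U_{uv}(\theta_u-\theta_v)\Big).$$
This law is invariant under adding a constant to all angles.

Fix an integer $M\ge3$ and set $w=\pi/M$. We take $M$ large enough that every $U\in\mathcal U$ is $C^1$ on $[-w,w]$, with $U'>0$ on $(0,w]$. For $0<a\le w$, put
$$m(a)=\min_{U\in\mathcal U}\min_{[a,w]}U',\qquad K=\max_{U\in\mathcal U}\max_{[0,w]}U',\qquad \overline U(a)=\max_{U\in\mathcal U}U(a).$$
Then $m(a)>0$. Since the potentials are even, $U'(0)=0$, and so
$$\overline U(a)=o(a)\quad\text{as }a\to0.\tag{2}$$
All constants below depend only on $\mathcal U$, $\Delta$ and $M$.

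### 2.2. Further notation

The multiples of $w$, called *walls*, cut the circle into $2M$ open arcs, called *chambers*. Let $I=(0,w)$. The reflections $r_k:\theta\mapsto2kw-\theta$, for $0\le k<M$, generate a group $\Gamma$ of order $2M$. It acts simply transitively on the chambers. Almost surely there is therefore a unique decomposition
$$\theta_x=g_x\varphi_x,\qquad g_x\in\Gamma,\quad\varphi_x\in I.$$
The *depth* of $x$ is $d_x=\min(\varphi_x,w-\varphi_x)$. This is the distance from $\theta_x$ to the nearest wall.

A *quad* is a subgraph $Q$ of $(V,E)$ drawn in the plane, whose outer face is bounded by a cycle and whose inner faces are bounded by cycles of length at most $\Delta$. It comes with four distinct corners on the outer cycle. These split the cycle into its left, bottom, right and top sides, each containing its two corners.

A *link* is a pair of distinct vertices of $Q$ on a common inner face. For each link we fix a path joining its endpoints along the boundary of such a face, and call it the *route* of the link. A route has at most $\Delta$ vertices. A *chain* is a sequence of distinct vertices in which consecutive vertices form links.

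We use the following classical fact; see [15, Chapter 2]. After the inner faces are triangulated by chords, it is the statement that the game of Hex has no draws.

**Proposition 3.** *If the vertices of a quad are coloured blue and yellow, then there is a blue chain from left to right or a yellow chain from bottom to top.*

## 3. Crossing estimates and consequences for spin percolation

### 3.1. Crossing a quad within one chamber

For a set $\omega$ of edges of $Q$, let $\mathcal C_h$ be the event that $\omega$ contains a path from the left side to the right side. Define $\mathcal C_v$ in the same way for the bottom and top sides.

**Theorem 4.** *There exists $\beta_0=\beta_0(\mathcal U,\Delta,M)$ with the following property. For $\beta\ge\beta_0$ and any quad $Q$, the angles can be coupled with a random set $\omega$ of edges of $Q$ so that:*

1. *the spins at the endpoints of each edge of $\omega$ lie in the same chamber;*
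2. *$\mathbb E[\cos(\theta_x-\theta_y)\mid\omega]\ge0$ for all $x,y\in V$;*
3. *$\mathbb P(\mathcal C_h)+\mathbb P(\mathcal C_v)\ge1$.*

**Corollary 5.** *For $\beta\ge\beta_0$ and any quad, all two-point correlations are nonnegative, and*
$$\sum_{x\in\mathrm{left},\ y\in\mathrm{right}}\mathbb E\cos(\theta_x-\theta_y)+\sum_{x\in\mathrm{bottom},\ y\in\mathrm{top}}\mathbb E\cos(\theta_x-\theta_y)\ge\frac12 .$$

### 3.2. Consequences for spin percolation

**Theorem 6.** *Let $U$ be admissible and $\alpha\in(0,\pi)$. There exist $\beta_0<\infty$ and $c>0$ such that the following hold on $\mathbb T_L$, for all $\beta\ge\beta_0$, $n\geq 1$ and $L>2n$.*

1. *With probability at least $1/2$, the box $[0,n]^2$ has a nearest-neighbour left–right crossing whose spins lie in a common arc of length $\alpha$.*
2. *For each fixed arc of length $\alpha$, such a crossing with spins in that arc exists with probability at least $c$.*

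The corresponding question for the Gaussian free field, the spin-wave approximation of the rotator, was raised by Aru, Garban and Sepúlveda [4]. Gao, Nolin and Qian [13] found crossings of height $O(\sqrt{\log\log n})$. Tightness of the crossing height is the subject of a recent preprint of Fang and Xu [10]. Theorem 6 concerns the spin model itself, vortices included, and its proof uses no Gaussian structure.

### 3.3. Proofs

*Proof of Corollary 5 from Theorem 4.* If $x$ and $y$ are connected in $\omega$, property 1 gives $\cos(\theta_x-\theta_y)\ge\cos w\ge1/2$. Applying property 2 on the complementary event, we get
$$\mathbb E\cos(\theta_x-\theta_y)\ge\tfrac12\,\mathbb P(x\text{ and }y\text{ are connected in }\omega).$$
Sum over pairs on opposite sides and use property 3. ∎

*Proof of Theorem 1 from Corollary 5.* Take $Q=[0,n]^2\subset\mathbb T_L$. The two sums in Corollary 5 are equal by symmetry, so each is at least $1/4$. In the first sum, every difference $y-x$ has the form $(n,j)$ with $|j|\le n$, and each value occurs at most $n+1$ times. This gives (1).

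Now let $n$ and $L$ be even. Condition on the spins in columns $n/2$ and $(n+L)/2$. The two remaining cylinders are then independent, and their laws are mirror images of each other. Let $\mu_j$ be the conditional mean of $e^{i\theta_{(0,j)}}$. The Cauchy–Schwarz inequality and vertical translation invariance give
$$G(n,j)=\operatorname{Re}\mathbb E[\mu_0\overline{\mu_j}]\le\mathbb E|\mu_0|^2=G(n,0).$$
By (1), $G(n,0)\ge[4(n+1)(2n+1)]^{-1}\ge1/(16n^2)$. ∎

*Proof of Theorem 6 from Theorem 4.* Choose $M$ so large that also $w\le\alpha$, and take $Q=[0,n]^2$. Horizontal and vertical crossings with all spins in one chamber are equally likely. By properties 1 and 3, each has probability at least $1/2$. There are $2M$ chambers, so rotation invariance gives the second assertion with $c=1/(4M)$. ∎

## 4. Reflections

Each reflection $r_k$ fixes two antipodal walls, and these separate the circle into its two *sides*. Call a function $f:\Gamma^2\to[0,\infty)$ *ferromagnetic* if:

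- $f(hg,hg')=f(g,g')$ for all $h,g,g'\in\Gamma$;
- $f(g,g')\ge f(g,r_kg')$ whenever $gI$ and $g'I$ lie on the same side of $r_k$.

For example, $\mathbf 1\{g=g'\}$ is ferromagnetic. A probability measure on $\Gamma^V$ is *ferromagnetic* if it is proportional to a finite product of factors $f(g_x,g_y)$, each of which is ferromagnetic. The pairs $x,y$ need not be edges.

**Lemma 7.** *Let $(g_x)_{x\in V}$ have a ferromagnetic law.*

(i) *For every fixed $\varphi\in I^V$ and all $x,y\in V$, we have $\mathbb E\cos(g_x\varphi_x-g_y\varphi_y)\ge0$.*

(ii) *For every $S\subset V$, the probability that $g$ is constant on $S$ is at least $(2M)^{-|S|}$.*

*Proof.* Fix $k$ and condition on all the unordered pairs $\{g_x,r_kg_x\}$. The remaining randomness consists of signs $\sigma_x=\pm1$, recording the side of $r_k$ on which $g_xI$ lies. Each factor now has the form $A+B\sigma_u\sigma_v$ with $A,B\ge0$. The conditional law is thus invariant under $\sigma\mapsto-\sigma$. Expanding the product shows that under this law
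$$\mathbb E[\sigma_x\sigma_y]\ge0.\tag{3}$$

(i) The conditioning determines $|\sin(g_x\varphi_x-kw)|$, and we may take $\sigma_x$ to be the sign of this sine. By (3),
$$\mathbb E[\sin(g_x\varphi_x-kw)\sin(g_y\varphi_y-kw)]\ge0 .$$
Now sum over $k$, using
$$\sum_{k=0}^{M-1}\sin(a-kw)\sin(b-kw)=\frac M2\cos(a-b).$$

(ii) Fix $x\ne y$ and let $P(h)=\mathbb P(g_x=\mathrm{id},\,g_y=h)$. For $h\neq\mathrm{id}$, travel from $I$ to $hI$ crossing as few walls as possible. Let $r$ be the reflection in the last wall crossed. Then $rhI$ is one chamber closer to $I$, and it lies on the same side of $r$ as $I$. By (3) and the symmetry of the signs, $P(rh)\ge P(h)$.

Iterating gives $P(\mathrm{id})\ge P(h)$ for all $h$. By $\Gamma$-invariance, it follows that $\mathbb P(g_x=g_y)\ge1/(2M)$. Conditioning on $g_x=g_y$ leaves the law ferromagnetic, so the vertices of $S$ can be added one at a time. ∎

Away from the walls, an edge remains ferromagnetic after part of its strength has been removed.

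**Lemma 8.** *Let $U\in\mathcal U$ and $\varphi_u,\varphi_v\in I$. Suppose that either $\lambda=0$, or $d_u,d_v\ge s>0$ and $0\le\lambda\le s\,m(s)$. Then*
$$f(g,g')=\exp\big(-\beta U(g\varphi_u-g'\varphi_v)-\beta\lambda\mathbf 1\{g=g'\}\big)$$
*is ferromagnetic.*

*Proof.* Invariance holds because $\Gamma$ acts by isometries. If two points lie on the same side of a diameter, reflecting one of them cannot decrease their distance. By (U1), this settles the case $\lambda=0$. It also gives the required inequality for general $\lambda$ whenever $g\ne g'$.

It remains to check that $f(g,g)\ge f(g,g')$ for $g'\ne g$. A shortest arc from $g\varphi_u$ to $g'\varphi_v$ crosses a wall. Folded into $[0,w]$, it becomes a path from $\varphi_u$ to $\varphi_v$ that touches $0$ or $w$. Its length is therefore at least $a+2s$, where $a=|\varphi_u-\varphi_v|\le w-2s$. Hence
$$U(g\varphi_u-g'\varphi_v)\ge U(a+2s)\ge U(a+s)+s\,m(s)\ge U(a)+\lambda .\qquad∎$$

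## 5. Proof of Theorem 4

### 5.1. Plan of proof

We first construct the coupling, and then describe how its crossings are analysed.

A *bond* is a pair $(\ell,e)$, where $\ell$ is a link and $e$ is an edge of its route. Distinct links thus have distinct bonds, even when their routes overlap. Put $N=\Delta^5$. The links whose routes meet a given route have at most $N$ bonds in total. In particular, each edge carries at most $N$ bonds, and each vertex belongs to at most $N$ links.

The construction uses five constants, to be chosen in Section 5.3. They will satisfy
$$0<s_1<\delta\le s_2\le w/16,\qquad0<\gamma_1<\gamma_2,\qquad N\gamma_j\le s_j\,m(s_j)\quad(j=1,2).\tag{4}$$
Call a vertex $x$ *shallow* if $d_x<\delta$, *deep* if $d_x>w/2-\delta$, and *free* otherwise. A link has *type 2* if both its endpoints are deep, and *type 1* otherwise. A link of type $j$ is *eligible* if every vertex of its route has depth at least $s_j$. All these notions depend only on $\varphi$.

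Let $p\in[1/2,3/4]$. Given $\theta$, sample the following variables independently.

- **Colours $\chi$.** Deep vertices are blue and shallow vertices are yellow. A free vertex is blue with probability $p$ and yellow otherwise.
- **Bonds $\eta$.** If $\ell$ is an eligible link of type $j$ and $g_u=g_v$, the bond $(\ell,uv)$ is open with probability $1-e^{-\beta\gamma_j}$. All other bonds are closed.
- **Labels.** Each link receives a uniform label in $(0,1)$.

Let $\omega$ be the set of edges carrying an open bond. Its joint law with $\theta$ does not depend on $p$, and property 1 of Theorem 4 holds by construction. Property 2 follows from Lemma 7(i) and the next lemma.

**Lemma 9.** *The conditional law of $g$ given $(\varphi,\eta,\chi)$ is ferromagnetic.*

*Proof.* The colour probabilities depend only on $\varphi$, so this law is proportional to a product of one factor for each edge $uv$. If $uv$ carries an open bond, its factor is a multiple of $\mathbf 1\{g_u=g_v\}$.

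Otherwise the factor has the form in Lemma 8. Here $\lambda$ is the sum of the numbers $\gamma_j$ over the bonds on $uv$ whose links are eligible. If there are no such bonds, then $\lambda=0$. If there are some, let $j$ be the largest type among them. Then $d_u,d_v\ge s_j$ and $\lambda\le N\gamma_j\le s_jm(s_j)$, so Lemma 8 applies. ∎

Only property 3 remains. Adding $w/2$ to all angles replaces $d_x$ by $w/2-d_x$, and so exchanges shallow and deep vertices. At $p=1/2$ the two colours therefore play symmetric roles, and Proposition 3 yields
$$\mathbb P(\text{blue left–right chain})+\mathbb P(\text{blue bottom–top chain})\ge1.\tag{5}$$

Call a link *sound* if all its bonds are open, and *broken* otherwise. The routes of a chain of sound links lie in $\omega$. Our task is thus to remove the broken links from the chains in (5). We treat the left–right direction, the other being identical.

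The *cost* of a chain is the largest label among its broken links, or $0$ if it has none. Let $\tau$ be the least cost of a blue left–right chain, with $\tau=\infty$ if there is no such chain. When $0<\tau<\infty$, the almost surely unique link with label $\tau$ is the *passage point*, denoted by $\mathscr X$. Set
$$F(p,t)=\mathbb P(\tau\le t),\qquad0\le t\le1.$$
Then $F(p,1)$ is the probability of a blue left–right chain, and
$$F(p,0)\le\mathbb P(\mathcal C_h),\qquad F(p,1)-F(p,0)=\sum_\ell\mathbb P(\mathscr X=\ell).\tag{6}$$

By minimality, every blue left–right chain of cost $\tau$ goes through $\mathscr X$. We shall repair this link, gaining a factor exponential in $\beta$, in such a way that one of its endpoints is free afterwards. The crossing then depends on the colour of that endpoint. This will show that a small increase of $p$ compensates for all the broken links.

Two features of the construction make the repair possible. First, $\tau$ does not depend on $g$ once the bonds and colours are given. By Lemma 7(ii), we may therefore assume at bounded cost that all spins near $\mathscr X$ lie in one chamber. This is how vortices are eliminated. Second, making a deep vertex free costs some energy. This is needed only for links of type 2, and the larger constant $\gamma_2$ pays for it.

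### 5.2. Two propositions

A link is *$t$-usable* if it is sound or has label at most $t$. A *$t$-crossing* is a blue left–right chain of $t$-usable links. Such a crossing exists exactly when $\tau\le t$.

A link is *$t$-pivotal* if a $t$-crossing exists when the link is declared usable, but not when it is declared unusable. A vertex is *$t$-pivotal* if a $t$-crossing exists when the vertex is declared blue, but not when it is declared yellow. Put
$$q_\ell(p,t)=\mathbb P(\ell\text{ is broken and }t\text{-pivotal}),\qquad\rho_x(p,t)=\mathbb P(x\text{ is free and }t\text{-pivotal}).$$
The first proposition bounds the weight of a given passage point.

**Proposition 10.** *The constants in (4) and a constant $C$ can be chosen so that the following holds whenever $e^{-\beta\gamma_1}\le1/2$. For all $p\in[1/2,3/4]$, all $t\in[0,1]$ and every link $\ell=\{x,y\}$,*
$$q_\ell(p,t)\le Ce^{-\beta\gamma_1}\big(\rho_x(p,t)+\rho_y(p,t)\big).$$

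The second performs the sum over positions.

**Proposition 11.** *The function $F$ is a polynomial, and*
$$\partial_tF=\sum_\ell q_\ell,\qquad\partial_pF=\sum_x\rho_x .$$

*Proof of Theorem 4 from Propositions 10 and 11.* Choose $\beta_0$ so that
$$e^{-\beta_0\gamma_1}\le\min\{1/2,\,1/(4CN)\}.$$
Each vertex belongs to at most $N$ links. For $\beta\ge\beta_0$, the two propositions therefore give $\partial_tF\le\frac14\partial_pF$. It follows that $a\mapsto F(\frac12+\frac a4,\,1-a)$ is nondecreasing on $[0,1]$. Together with (6), this gives
$$\mathbb P(\mathcal C_h)\ge F(3/4,0)\ge F(1/2,1).$$
The same argument applies in the vertical direction, with the same $\omega$. Adding the two inequalities and using (5) proves property 3. ∎

### 5.3. Proof of Proposition 10

For $\varphi\in I^V$, let
$$H(\varphi)=\sum_{uv\in E}U_{uv}(\varphi_u-\varphi_v).$$
We first show that if a route comes very close to a wall between its endpoints, then moving it away from the wall lowers $H$. This holds whatever the surrounding spins are.

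**Lemma 12.** *For every $b\in(0,w/4]$ there exist $s\in(0,b/4]$ and $\kappa>0$ with the following property. Suppose that both endpoints of a route have depth at least $b$, and that some vertex of the route has depth less than $s$. Then $\varphi$ can be changed into $\varphi'$ by moving only inner vertices of the route, so that:*

(i) *all vertices of the route have depth at least $s$ in $\varphi'$;*

(ii) *the depth of each moved vertex increases, to a value less than $b/2$;*

(iii) *$H(\varphi')\le H(\varphi)-\kappa$;*

(iv) *$\varphi'-\varphi$ belongs to a set of at most $\Delta3^\Delta$ vectors, determined by $b$ and the route.*

*Proof.* Put $a_\Delta=b$. Using (2), choose $a_{\Delta-1},\dots,a_0>0$ in turn so that
$$a_i\le a_{i+1}/4,\qquad\Delta^2\,\overline U(2a_i)\le\tfrac12a_i\,m(a_{i+1}/2).\tag{7}$$
Let $s=a_0$ and $\kappa=\min_{0\le i<\Delta}\frac12a_i\,m(a_{i+1}/2)$.

The route has at most $\Delta$ vertices, and one of them has depth below $a_0$. Hence one of the $\Delta$ intervals $[a_i,a_{i+1})$ contains none of their depths. Take the least such $i$. Move every vertex of the route with depth less than $a_i$ a distance $a_i$ away from its nearest wall. The new depths of these vertices lie in $(a_i,2a_i)$, which gives (i), (ii) and (iv).

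To prove (iii), consider an edge $uv$ with $u$ moved. By the symmetry $\varphi\mapsto w-\varphi$, we may assume that $\varphi'_u=\varphi_u+a_i$. There are two cases.

- If $\varphi'_v\ge\varphi'_u$, then $0\le\varphi'_v-\varphi'_u\le\varphi_v-\varphi_u$, because $\varphi'_v\le\varphi_v+a_i$. The energy of the edge does not increase.
- Otherwise $0<\varphi'_u-\varphi'_v<2a_i$, and its energy increases by at most $\overline U(2a_i)$.

At most $\Delta^2$ edges have a moved endpoint.

Some vertex of the route is moved, and the endpoints of the route are not. So the route contains an edge from a moved vertex to an unmoved one, and the latter has depth at least $a_{i+1}$. The absolute difference along this edge decreases by $a_i$, and it remains at least $a_{i+1}-2a_i\ge a_{i+1}/2$. Its energy therefore drops by at least $a_i\,m(a_{i+1}/2)$. Now (7) gives (iii). ∎

We can now fix the constants. Let $(s_2,\kappa_2)$ be given by Lemma 12 with $b=w/4$, and put
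$$\gamma_2=\frac{\min\{s_2m(s_2),\kappa_2\}}{4N},\qquad\delta=\min\Big\{s_2,\frac{\gamma_2}{8\Delta K}\Big\}.$$
Then let $(s_1,\kappa_1)$ be given by Lemma 12 with $b=\delta$, and put
$$\gamma_1=\frac{\min\{s_1m(s_1),\kappa_1,\gamma_2\}}{4N}.$$
These choices satisfy (4).

*Proof of Proposition 10.* The labels are independent of all the other variables, so we condition on them throughout. Let $D(\varphi,g,\eta,\chi)$ be the joint density of the remaining variables, with respect to Lebesgue measure in $\varphi$ and counting measure in the rest. Up to normalisation, it is a product of edge weights, bond probabilities and colour probabilities. Write $D(\varphi,\eta,\chi)$ for its sum over $g$.

Let $S$ consist of the vertices of the route of $\ell$, their neighbours in $(V,E)$, and the vertices of all routes that meet this route. Its size is bounded in terms of $\Delta$. By Lemmas 9 and 7(ii),
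$$D(\varphi,\eta,\chi)\le(2M)^{|S|}\sum_{g\text{ constant on }S}D(\varphi,g,\eta,\chi).\tag{8}$$

**The repair.** Let $\mathcal A$ be the set of triples $(\varphi,\eta,\chi)$ of positive density for which $\ell$ is broken and $t$-pivotal. On $\mathcal A$, both $x$ and $y$ are blue, so both have depth at least $\delta$. Let $j$ be the type of $\ell$. We define $(\varphi',\eta',\chi)$ in three steps.

1. If $\ell$ is not eligible, apply Lemma 12 to its route, with $b=\delta$ if $j=1$ and $b=w/4$ if $j=2$.
2. If $j=2$, add $2\delta$ to $\varphi_x$. The new depth of $x$ lies in $(w/2-3\delta,\,w/2-\delta)$, and $H$ increases by at most $2\delta\Delta K\le\gamma_2/4$.
3. Open all bonds of $\ell$.

All colours, and all bonds of the other links, are left unchanged.

After the repair, $\ell$ is an eligible link of type 1 with a free endpoint. It is sound, and it is still $t$-pivotal, because pivotality depends only on the colours and on the usability of the other links. So a $t$-crossing exists, and every $t$-crossing visits both $x$ and $y$. The repair therefore maps $\mathcal A$ into the event
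$$\mathcal B=\{x\text{ or }y\text{ is free and }t\text{-pivotal}\}.$$

We record three further properties of the repair.

**(a)** Each moved vertex is either free afterwards, or shallow both before and after. Indeed, step 1 produces depths below $\delta/2$ when $j=1$, and depths in $[s_2,w/8)$ when $j=2$. In particular, no vertex becomes deep.

**(b)** Every eligible link remains eligible. Indeed, types can only change from 2 to 1. The only depth that can decrease is that of $x$ in step 2, and it stays above $s_2$.

**(c)** Suppose that $j=1$ or that $\ell$ was eligible. Then any link that is eligible of type 2 after the repair was already so before it. Indeed, in these cases no depth is raised from below $s_2$ to $s_2$ or more.

**The gain in density.** Fix $g$ constant on $S$ with $D(\varphi,g,\eta,\chi)>0$. We compare the factors of $D$ before and after the repair.

Every edge with a moved endpoint lies within $S$. The product of the edge weights is therefore multiplied by exactly $e^{\beta(H(\varphi)-H(\varphi'))}$. By (a), the product of the colour probabilities is multiplied by at least $4^{-\Delta}$.

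At most $N$ bond probabilities change, and the edges of these bonds lie within $S$. They are bounded as follows.

- Such a bond that is open in $\eta'$ has new probability at least $1/2$. This follows from (b) and from the eligibility of $\ell$ after the repair.
- Such a bond that is closed in $\eta'$ has new probability at least $e^{-\beta\gamma_2}$. In the cases covered by (c), its probability is either unchanged or at least $e^{-\beta\gamma_1}$.
- If $\ell$ was eligible, one of its bonds was closed, and this bond had probability $e^{-\beta\gamma_j}$ before the repair.
- If $\ell$ was eligible of type 1, no vertex moves, and only the factors of its own bonds change.

Altogether,
$$D(\varphi',g,\eta',\chi)\ge2^{-N}4^{-\Delta}e^{\beta\Lambda}\,D(\varphi,g,\eta,\chi),$$
where $\Lambda$ is given by the following table.

| State of $\ell$ before the repair | $\Lambda$ |
|---|---|
| type 1, eligible | $\gamma_1$ |
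| type 1, not eligible | $\kappa_1-N\gamma_1$ |
| type 2, eligible | $\gamma_2-\gamma_2/4-N\gamma_1$ |
| type 2, not eligible | $\kappa_2-\gamma_2/4-N\gamma_2$ |

We have $\kappa_1\ge4N\gamma_1$, $\gamma_2\ge4N\gamma_1$ and $\kappa_2\ge4N\gamma_2$. Hence $\Lambda\ge\gamma_1$ in every case. Summing over $g$ and using (8), we obtain on $\mathcal A$ that
$$D(\varphi,\eta,\chi)\le(2M)^{|S|}\,2^N4^\Delta\,e^{-\beta\gamma_1}\,D(\varphi',\eta',\chi).\tag{9}$$

**Integration.** Partition $\mathcal A$ according to the vector $\varphi'-\varphi$ and the original states of the bonds of $\ell$. By Lemma 12(iv), the number of parts is bounded in terms of $\Delta$. On each part the repair is injective and translates $\varphi$ by a fixed vector, so it preserves the reference measure. Integrating (9) over each part gives
$$\mathbb P(\mathcal A)\le Ce^{-\beta\gamma_1}\,\mathbb P(\mathcal B).$$
Averaging over the labels completes the proof. ∎

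### 5.4. Proof of Proposition 11

Condition on $(\theta,\eta)$, whose law does not depend on $p$. The colours of the free vertices are then independent Bernoulli variables with parameter $p$. The indicators that the broken links are $t$-usable are independent Bernoulli variables with parameter $t$, independent of the colours.

The event $\{\tau\le t\}$ is increasing in these finitely many variables. Hence $F$ is a polynomial, and Russo's formula gives $\partial_pF=\sum_x\rho_x$.

Almost surely the labels are distinct. A link with label $a$ is then the passage point exactly when it is broken and $a$-pivotal. For fixed $a$, the latter event does not depend on the label of that link. Therefore
$$\mathbb P(\mathscr X=\ell,\ \tau\le t)=\int_0^tq_\ell(p,a)\,da .$$
Summing over $\ell$ gives
$$F(p,t)-F(p,0)=\int_0^t\sum_\ell q_\ell(p,a)\,da.$$
The integrand is a polynomial, so differentiation yields $\partial_tF=\sum_\ell q_\ell$. ∎

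## References

[1] M. Aizenman. On the slow decay of O(2) correlations in the absence of topological excitations: remark on the Patrascioiu–Seiler model. *J. Stat. Phys.* **77** (1994).

[2] M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* **63** (1991).

[3] M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

[4] J. Aru, C. Garban and A. Sepúlveda. Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF. arXiv:2212.06767.

[5] V. L. Berezinskii. Destruction of long-range order in one-dimensional and two-dimensional systems having a continuous symmetry group I. *Sov. Phys. JETP* **32** (1971).

[6] O. Cohen-Alloro and R. Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. *Ann. Appl. Probab.* **30** (2020).

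[7] P. Dario, D. van Engelenburg and C. Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.

[8] R. G. Edwards and A. D. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* **38*** (1988).

[9] D. van Engelenburg and M. Lis. An elementary proof of phase transition in the planar XY model. *Comm. Math. Phys.* **399** (2023).

[10] X. Fang and Y. Xu. Tightness of bulk crossing heights for the planar discrete Gaussian free field. arXiv:2611.20051.

[11] J. Fröhlich and T. Spencer. The Kosterlitz–Thouless transition in two-dimensional Abelian spin systems and the Coulomb gas.*Comm. Math. Phys.* **81** (1981).

[12] M. Gagnebin and Y. Velenik. Upper bound on the decay of correlations in a general class of O(N)-symmetric models. *Comm. Math. Phys.* **332** (2014).

[13] Y. Gao, P. Nolin and W. Qian. Percolation of discrete GFF in dimension two II. Connectivity properties of two-sided level sets. arXiv:2409.16273.

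[14] J. Ginibre. General formulation of Griffiths' inequalities. *Comm. Math. Phys.* **16** (1970).

[15] H. Kesten. *Percolation Theory for Mathematicians.* Birkhäuser, 1982.

[16] D. Kiss, I. Manolescu and V. Sidoravicius. Planar lattices do not recover from forest fires. *Ann. Probab.* **43** (2015), 3216–3238.

[17] J. M. Kosterlitz and D. J. Thouless. Ordering, metastability and phase transitions in two-dimensional systems. *J. Phys. C* **6** (1973).

[18] P. Lammers. Height function delocalisation on cubic planar graphs. *Probab. Theory Related Fields* **182** (2022).

[19] OpenAI. BKT universality for height and planar spin fields. Preprint, 2026, github.com/openai/math.

[20] A. Patrascioiu and E. Seiler. Phase structure of two-dimensional spin models and percolation. *J. Stat. Phys.* **69** (1992).

[21] R. Peled and Y. Spinka. Lectures on the spin and loop O(n) models. arXiv:1708.00058.

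[22] F. Plaga. Phase transitions in generalized XY models. arXiv:2608.04972.

[23] U. Wolff. Collective Monte Carlo updating for spin systems. *Phys. Rev. Lett.* **62** (1989).
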